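\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\roman*)}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\vol}{\operatorname{vol}}
\renewcommand{\d}{\mathrm{d}}
\def\defn#1{{\bfseries\itshape #1}}

\title{Ergodic motion under arbitrarily weak\\ analytic symmetry breaking}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
When the torus symmetry of a non-degenerate integrable system is slightly broken, KAM theory keeps the momentum of most trajectories almost constant for ever. We show that the opposite can happen for non-abelian symmetry, in the real-analytic category and along a fixed one-parameter family. For a superintegrable Hamiltonian $h$ with two degenerate degrees of freedom and at least five in all, we find analytic families $h_\lambda$ with $h_0=h$ which, for \emph{every} small $\lambda>0$, are ergodic on almost all energy levels of a fixed open set of nearly full volume. Arnold diffusion of order one then takes place for most initial conditions.
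\vspace{6pt}

\noindent\textit{Keywords:} Symmetry breaking, hamiltonian systems, ergodicity, Arnold diffusion
\end{abstract}

\section{Introduction}

A symmetry of a hamiltonian system provides special solutions, the relative equilibria, and a conserved quantity, the momentum. If an invariant Hamiltonian $h$ is embedded in a family $h_\lambda$ with less symmetry, one would like to know what remains of each. Fontaine and Montaldi \cite{FM}, extending \cite{GMO}, bound from below the number of relative equilibria that survive. These have their velocity in the Lie algebra of the residual group, so they are exceptional. This paper is about the fate of the typical stationary motion, and of its momentum.

Suppose that every trajectory of $h$ is a relative equilibrium. If the group is a torus of maximal dimension and $h$ is non-degenerate, KAM theory gives the answer. Invariant tori fill the phase space up to measure $O(\sqrt\lambda)$ \cite{Poschel}, the momentum hardly moves along them, and the ergodic hypothesis fails.

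If the group is non-abelian the system is \defn{superintegrable}: its invariant tori have less than half the dimension of the phase space \cite{Fasso}. A perturbation makes the momentum precess along its coadjoint orbit at a speed of order $\lambda$. The \defn{actions}, which label that orbit and determine the energy, are far more rigid. For analytic perturbations of a steep $h$ they stay almost constant for exponentially long times \cite{Nekhoroshev}. Under non-degeneracy conditions \emph{on the perturbation} they do so for ever on a set of positive measure. This is Arnold's theorem on properly degenerate systems \cite{Arnold63}, which underlies the stability results for the planetary problem \cite{CP}. It is natural to ask how much of this stability is owed to $h$ alone.

We prove that $h$ alone guarantees no fixed proportion of stable motions. Let $h$ be an analytic superintegrable Hamiltonian with $n\ge5$ degrees of freedom and tori of dimension $n-2$ (Definition \ref{def:system}), and let $\eta>0$. Theorem \ref{thm:main} provides an analytic family
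\begin{equation}\label{eq:family}
h_\lambda=h+\lambda K+\lambda^3\beta P
\end{equation}
and an open set $\Omega$ of relative volume greater than $1-\eta$ such that, for every sufficiently small $\lambda>0$, the flow of $h_\lambda$ is ergodic on $\Omega$ in the following sense.

\begin{definition}\label{def:ergodic}
A Hamiltonian is \defn{ergodic on} an invariant open set if every measurable first integral on that set is almost everywhere a function of the energy. Equivalently, the flow is ergodic on almost every energy level of the set, for the microcanonical measure.
\end{definition}

None of $K,\beta,P,\Omega$ depends on $\lambda$. The functions $K$ and $\beta$ are constructed, and $P$ is generic. No condition is put on the twist of $h$, which may be strictly convex in the actions. It follows that for almost every initial condition in $\Omega$ the actions wander over nearly the whole energy surface, and this consequence holds for $n=4$ as well (Corollary \ref{cor:diffusion}).

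The closest earlier result is due to Katok \cite{Katok}, who approximates flows contained in a torus action by smooth ergodic ones. There the frequencies do not vary with the actions. Near general integrable systems, smooth perturbations can create positive metric entropy \cite{BCI} or wandering domains \cite{LMS}, but on small sets. The study of drifting trajectories goes back to \cite{Arnold64}. The use of a chaotic subsystem to drive the drift appears in \cite{NP}, which gives robustly transitive sets, and in \cite{GT}, which gives drifting orbits for generic analytic maps. These two results are topological and do not concern volume. We know of no earlier analytic family through an integrable Hamiltonian with twist in which the drifting trajectories keep a volume bounded below as $\lambda\to0$.

Section \ref{s:slow} constructs $K$, so that the precession is an Anosov flow on most of the phase space. Section \ref{s:prelim} recalls the results from hyperbolic dynamics that we use, chiefly a theorem of Burns and Wilkinson. In Section \ref{s:main} ergodicity is reduced to a non-degeneracy condition on homoclinic orbits, in the spirit of the scattering map of \cite{DLS}. Applications to rigid bodies and to Kepler problems follow. Section \ref{s:generic} shows that a generic $P$ satisfies the condition for all $\lambda$ at once. The splittings involved are expected to be exponentially small in $\lambda$, but we never have to estimate them, because the condition fails only in arbitrarily high codimension.

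\section{Symmetry breaking for the slow motion}\label{s:slow}

\subsection{The unperturbed system}

Throughout, $T=\R^d/2\pi\Z^d$ with $d\ge2$, and spaces of smooth functions carry the topology of $C^\infty$ convergence on compact sets.

\begin{definition}\label{def:system}
A \defn{superintegrable system of complexity two} consists of a real-analytic symplectic manifold $(M,\omega)$ of dimension $2d+4$ and finite volume, a free analytic action of $T$ with momentum map $I:M\to B=I(M)\subset\R^d$, and an analytic Hamiltonian $h=g\circ I$, such that
\begin{enumerate}
\item $M/T\to B$ is a locally trivial bundle with connected fibres,
\item some diffeomorphism $B\cong J\times\R^{d-1}$, with $J$ an open interval, turns $g$ into the first projection.
\end{enumerate}
\end{definition}

The fibres in (i) are the reduced spaces, which are symplectic $4$-manifolds. Condition (ii) holds near any regular point of $g$. We also fix two classes of functions on $M$:
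\begin{itemize}
\item a Poisson algebra $\cA$ of analytic $T$-invariant functions which contains $1$ and $h$, is dense in $C^\infty(M)^T$, and contains a dense set of the smooth functions of $I$;
\item a Banach space $\cB$, continuously and densely embedded in $C^\infty(M)$, with open unit ball $\cB_1$.
\end{itemize}

\begin{remark}
One can always take for $\cA$ all analytic invariant functions. In the examples $\cA$ consists of polynomials, and $\cB$ of the real functions that are bounded and holomorphic on a fixed complex neighbourhood. Since $g$ need not depend on all the actions, a more degenerate system is covered whenever its torus can be enlarged to one of complexity two.
\end{remark}

\subsection{Packing the reduced spaces by geodesic flows}

By a theorem of Givental \cite{Givental}, the closed non-orientable surface $L$ of Euler characteristic $-4$ has a Lagrangian embedding in $(\R^4,\omega_0)$. Give $L$ a metric of constant negative curvature. After scaling the metric, Weinstein's neighbourhood theorem identifies $X=\{(q,p)\in T^*L:|p|\le1\}$ with a compact domain in $\R^4$. Its boundary $Y$ is connected and carries the geodesic flow, which is Anosov.

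A \defn{copy} of a domain of $\R^4$ in a symplectic $4$-manifold is an embedding that pulls the symplectic form back to a positive constant times $\omega_0$.

\begin{lemma}\label{lem:packing}
Given $\eta>0$ there are a compact set $B_0=[E_1,E_2]\times\mathcal O\subset B$, with $\mathcal O$ a connected smooth domain, a finite covering $\widehat B$ of a product neighbourhood of $B_0$, and a smooth family of copies $j_b$ of $X$ in the reduced space below $b\in\widehat B$, such that
\begin{enumerate}
\item the copies lying in the same reduced space are disjoint;
\item the preimage in $M$ of the copies over $B_0$ has volume greater than $(1-\eta)\vol M$;
\item the bundle $M\to M/T$ pulls back to a trivial bundle over $\widehat B\times X$;
\item $\widehat B$ is connected if $d\ge3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Below, ``nearly all'' means all but a fraction that can be made as small as we please. Let $D$ be the closed unit ball of $\R^4$.

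\emph{A pattern in $D$.} A bounded open set contains finitely many disjoint closed balls filling half of its volume. In each of them place a copy of $X$, by translation and dilation, taking up a fixed fraction of the ball. Start with the interior of $D$ and repeat this in the complement of the copies already placed. We obtain disjoint copies $X_1,\dots,X_k$ filling nearly all of $D$, such that each $X_i$ lies in a ball which misses $X_1,\dots,X_{i-1}$.

This pattern can be taken apart. Shrink $X_k$ inside its ball and carry it far away through the complement of the other copies, which is connected because $Y$ is. Do the same with $X_{k-1}$, and so on. Once separated, the copies can be exchanged. So there is a path of disjoint copies from $(X_1,\dots,X_k)$ to $(X_2,\dots,X_k,X_1)$. After a time-dependent dilation this path stays in $D$.

\emph{Balls in the reduced spaces.} If $d=2$ let $\mathcal O$ be a long interval. If $d\ge3$ let $\mathcal O\cong S^1\times D^{d-2}$ be a large ball minus a thin neighbourhood of a subspace of codimension two, with rounded corners. In the latter case call \emph{walls} the parts of $B_0$ over two short disjoint arcs of $S^1$. We may assume that nearly all of $M$ lies over $B_0$ and off the walls.

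By the theorems of Darboux and Vitali, a reduced space of finite volume is nearly filled by finitely many disjoint copies of $D$. By Moser's method these extend smoothly to the neighbouring reduced spaces. Apply Vitali's theorem again, at the Lebesgue points of the function giving the reduced volume. We get finitely many disjoint closed cubes in the interior of $B_0$, off the walls, and over each cube a smooth family of disjoint copies of $D$, which together fill nearly all of $M/T$. Replacing one small ball by several smaller ones, we may assume that every cube has the same number $m$ of balls.

The centres and normalised derivatives of these balls are sections, over the cubes, of the bundle whose fibre consists of $m$ distinct points of the reduced space with symplectic frames. This bundle is trivial because $B$ is contractible, and its fibre is connected. We can therefore deform a constant section, near the cubes, so that it agrees with the given ones. Across the first wall we replace it by a path from the constant configuration to its cyclic relabelling.

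The parametric Darboux theorem gives charts with these centres and frames. They can be taken to agree with the given charts over slightly smaller cubes, since Moser's correction is the identity where a chart is already symplectic. Use the given balls over most of each cube, shrink them near its boundary, and use very small balls elsewhere. They are disjoint in each reduced space.

\emph{Conclusion.} Put the pattern in every ball. Across the second wall, permute the pattern in the first ball cyclically. This defines a covering $\widehat B$ with $mk$ sheets, satisfying (i) and (ii). For $d\ge3$ its monodromy is a cycle of length $mk$, which gives (iv). Contracting each ball to its centre shows that $j$ is homotopic to a map factoring through $\widehat B$. Every component of $\widehat B$ is homotopy equivalent to a point or a circle, so (iii) follows.
\end{proof}

\subsection{The first order term}

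We now make the construction analytic. The delicate point is that a family of closed orbits of an analytic flow need not lie in the zero set of any non-zero global analytic function, and we shall need one that does.

\begin{proposition}\label{prop:K}
Given $\eta>0$ there are $K,\beta\in\cA$ and a relatively compact open set $\Omega\subset M$, connected if $d\ge3$, with $\vol\Omega>(1-\eta)\vol M$ and the following properties. A neighbourhood of $\overline\Omega$ has $T$-equivariant coordinates $(a,y,\theta)\in A^+\times Y\times T$, where $A^+$ is a compact manifold with boundary, in which $\Omega=A\times Y\times T$, and:
\begin{enumerate}
\item $(I,K)$ depends only on $a$ and defines a local diffeomorphism $A^+\to\R^{d+1}$. For $\lambda>0$, each non-empty level of $e_\lambda=h+\lambda K$ in a component of $A$ is connected, and its image under $I$ contains a whole level of $g|_{I(\Omega)}$.
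\item $X_h=\nu(a)\cdot\partial_\theta$ and $X_K=R_a(y)+w(a,y)\cdot\partial_\theta$, where $\nu=\nabla g$ and each $R_a$ is an Anosov vector field on $Y$.
\item $R_a$ has two disjoint closed orbits $\gamma_a,\gamma'_a$ such that $\Gamma=\{y\in\gamma_a\}$ and $\Gamma'=\{y\in\gamma_a'\}$ are analytic symplectic submanifolds. Every strong stable (resp.\ unstable) segment of $R_a$ of a certain fixed length crosses the local weak unstable (resp.\ stable) manifold of $\gamma_a$.
\item $\beta=\beta_1\beta_2$. Here $\beta_1$ is a function of $a$, positive on $A$ and zero on $\partial A$, and $\beta_2$ vanishes exactly on $\Gamma\cup\Gamma'$, to fourth order.
\item For every $\lambda>0$ and almost every $a\in A$, the flow of $h+\lambda K$ on the torus $\Gamma_a=\{a\}\times\gamma_a\times T$ is ergodic.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{A smooth model.} Use Lemma \ref{lem:packing} to regard $b$ and the functions on $X$ as invariant functions on a subset of $M$. Choose $0<c_1<c_2<1$ so that the part of this subset over $B_0$ where $c_1<|p|^2<c_2$ still has volume greater than $(1-\eta)\vol M$. We work on a small compact neighbourhood $U$ of that part.

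Let $\gamma$ be a separating simple closed geodesic of $L$, given by a regular equation $f_1=0$, and put $f_2=\langle p,\d f_1\rangle$. The set $\{f_1=f_2=0\}$ consists of the covectors tangent to $\gamma$, in either direction, and $\rho=\{f_1,f_2\}$ does not vanish on it. Fix $I^0$ in the interior of $B_0$ and non-zero functions $\psi_1,\dots,\psi_d\in C_c^\infty(c_1,c_2)$ with disjoint supports. Set
\[
K_0=|p|^2+\varepsilon\sum_{l=1}^d(I_l-I^0_l)\,\psi_l(|p|^2).
\]
For small $\varepsilon$ the reduced flow of $K_0$ on each level of $a=(b,K_0)$ is a constant multiple of the geodesic flow. In particular $X_{K_0}$ is tangent to $\{f_1=f_2=0\}$.

Write $a=(b,c)$, and let $\gamma_a$ be one of the two closed orbits given by $\gamma$. Let $\tau(a)$ be its period, and let $\Delta(a)\in T$ be the element by which its lifts to $M$ fail to close. On each sheet over $I^0$, the period $\tau$ is a constant times $c^{-1/2}$, and the term in $\varepsilon$ adds $\varepsilon\tau\psi_l$ to $\Delta_l$. The functions $\partial_c\tau$ and $\partial_c(\tau\psi_l)$ are linearly independent. Hence the Gram determinant of the functions of $c$
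\begin{equation}\label{eq:indep}
\partial_c\tau,\ \partial_c\Delta_1,\ \dots,\ \partial_c\Delta_d
\end{equation}
is a non-zero polynomial in $\varepsilon$. Fix a small $\varepsilon$ for which they are independent on every sheet over $I^0$.

\emph{Approximation.} We use Dirac's correction for constraints \cite{Dirac}, with the denominators cleared. For any invariant functions $f_1,f_2,u$ put $\rho=\{f_1,f_2\}$ and
\[
\alpha_i=2u\{\rho,f_i\}+\rho\{u,f_i\},\qquad
\mathcal D(f_1,f_2,u)=\rho^2u-\alpha_2f_1+\alpha_1f_2 .
\]
Since $\{\rho^2u,f_i\}=\rho\alpha_i$, the brackets $\{\mathcal D,f_i\}$ vanish wherever $f_1=f_2=0$.

In the model, choose $u$ smooth and equal to $K_0/\rho^2$ near $\{f_1=f_2=0\}$. The $\alpha_i$ then vanish on this set, so $K_0-\mathcal D$ vanishes there to second order. Consequently, on $U$,
\begin{equation}\label{eq:dirac}
K_0=\mathcal D(f_1,f_2,u)+u_1f_1^2+u_2f_1f_2+u_3f_2^2
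\end{equation}
with smooth invariant $u_1,u_2,u_3$. Now replace $f_1,f_2,u,u_1,u_2,u_3$ by close approximations from $\cA$, keeping their names, and let $K$ be the resulting right hand side of \eqref{eq:dirac}. Then $K\in\cA$ is as close to $K_0$ on $U$ as we wish, and $X_K$ is exactly tangent to the new set $\{f_1=f_2=0\}=\Gamma\cup\Gamma'$.

Let $\chi\in\cA$ be a function of $I$ close to a regular defining function of $\mathcal O$, positive inside. Define
\begin{gather*}
\Omega=\{z\in U: E_1<h<E_2,\ \chi>0,\ c_1<K<c_2\},\\
\beta_1=(h-E_1)(E_2-h)\,\chi\,(K-c_1)(c_2-K),\qquad \beta_2=(f_1^2+f_2^2)^2 .
\end{gather*}
The map $a=(b,K)$ is close to the trivial fibration $(b,K_0)$. With Lemma \ref{lem:packing}(iii) this gives the coordinates, and (iv) is clear. A level of $e_\lambda$ is the graph $c=(E-g(b))/\lambda$ over the set where $\chi>0$ and $g$ lies in an interval, and (i) follows.

The Anosov property is open, which gives (ii). Since $\rho\neq0$ on $\Gamma\cup\Gamma'$, these manifolds are symplectic. The crossing property in (iii) holds for the geodesic flow by compactness and the density of all horocycles \cite{Hedlund}. It persists because the crossings are transverse and compact pieces of leaves vary continuously.

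The independence of \eqref{eq:indep} also persists. The flow of $h+\lambda K$ on $\Gamma_a$ is a suspension of the translation of $T$ by $\Delta+\lambda^{-1}\tau\nu$. If (v) failed, there would be $\mathbf m\in\Z^d\setminus\{0\}$ such that $\mathbf m\cdot(\Delta+\lambda^{-1}\tau\nu)=0$ modulo $2\pi$ on a set of positive measure. By analyticity this would hold on a component of $A$. Differentiating in $c$ over $I^0$, where $\nu$ is constant, contradicts the independence.
\end{proof}

\section{Hyperbolic preliminaries}\label{s:prelim}

Let $F$ be a smooth diffeomorphism of a closed Riemannian manifold $N$. Suppose that $TN=E^s\oplus E^c\oplus E^u$ is a continuous invariant splitting and that, for some $C>1$, unit vectors in the three bundles satisfy
\begin{equation}\label{eq:PH}
\|DFv^s\|<C^{-2},\qquad C^{-1}<\|DFv^c\|<C,\qquad \|DFv^u\|>C^{2}.
\end{equation}
Then $F$ is \defn{partially hyperbolic} and \defn{centre bunched}. We use the following standard facts \cite{BP,HPS}.

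The bundles $E^s$ and $E^u$ integrate uniquely to the \defn{strong stable} and \defn{strong unstable} foliations. These are absolutely continuous: the union of the leaves through a null subset of a smooth transversal has zero volume. Further, \eqref{eq:PH} can be checked with cones. Suppose that a compact family of invertible linear maps respects a given continuous splitting and satisfies \eqref{eq:PH}. If $DF$ is everywhere close enough to a member of the family, then $F$ satisfies \eqref{eq:PH} for an invariant splitting close to the given one.

A set is \defn{bi-saturated} if it is a union of strong stable leaves and also a union of strong unstable leaves.

\begin{theorem}[Burns--Wilkinson {\cite[Theorem 5.1]{BW}}]\label{thm:BW}
Let $F$ be a $C^2$, partially hyperbolic and centre bunched diffeomorphism. Suppose that a measurable set agrees, up to null sets, both with a union of strong stable leaves and with a union of strong unstable leaves. Then its set of Lebesgue density points is bi-saturated.
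\end{theorem}

\begin{theorem}[Invariant manifolds \cite{Fenichel,HPS}]\label{thm:NHIM}
Let a smooth flow have a partially hyperbolic time-$t_0$ map. Let $\Gamma$ be a closed invariant submanifold of dimension $\dim E^c$, along which the derivative of the flow grows at most polynomially in both time directions. Then the unions $W^s(\Gamma)$ and $W^u(\Gamma)$ of the strong leaves through $\Gamma$ are smooth immersed submanifolds, tangent to $E^s\oplus E^c$ and $E^c\oplus E^u$. The projections along the leaves,
\[
\pi_+:W^s(\Gamma)\to\Gamma,\qquad \pi_-:W^u(\Gamma)\to\Gamma,
\]
are smooth submersions commuting with the flow. Among such flows, compact pieces of these manifolds and maps depend continuously on the vector field in the $C^\infty$ topology, and smoothly on finitely many parameters.
\end{theorem}

Polynomial growth ensures the rate conditions of every order. Parameters are treated as additional variables along $\Gamma$, so the derivatives with respect to them also depend continuously on the family.

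\section{Symmetry breaking for the momentum}\label{s:main}

Fix $K,\beta,\Omega$ as in Proposition \ref{prop:K}, and define $h_\lambda$ by \eqref{eq:family} with $P\in\cB_1$. The functions of $a$ Poisson commute, so $\dot a$ is divisible by $\beta_1$. Thus each fibre $\{a\}\times Y\times T$ with $a\in\partial A$ is invariant, and hence so is $\Omega$. The manifolds $\Gamma$ and $\Gamma'$ are invariant too, and on them the flow is that of $h+\lambda K$.

\subsection{Hyperbolicity for all small $\lambda$}

To apply Section \ref{s:prelim} we need a closed manifold. Let $\widetilde A$ be the double of $A^+$ and put $N=\widetilde A\times Y\times T$. Pull back $R_a,w,\nu,\gamma_a$ by a smooth map $\widetilde A\to A^+$ equal to the identity near $\overline A$. Multiply the vector field $X_{\beta P}$ by a cut-off function of $a$, equal to $1$ near $\overline A$ and supported where that map is the identity, and call the result $V$. The vector field
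\begin{equation}\label{eq:model}
R_a(y)+\big(\lambda^{-1}\nu(a)+w(a,y)\big)\cdot\partial_\theta+\lambda^2V
\end{equation}
on $N$ equals $\lambda^{-1}X_{h_\lambda}$ near $\overline\Omega$. From now on $\Gamma$ denotes the closed submanifold $\{y\in\gamma_a\}$ of $N$.

\begin{proposition}\label{prop:PH}
There are $t_0,\lambda_0>0$ such that the following hold for all $0<\lambda<\lambda_0$ and $P\in\cB_1$.
\begin{enumerate}
\item The time-$t_0$ map of \eqref{eq:model} satisfies \eqref{eq:PH} in a suitable metric, with $\dim E^s=\dim E^u=1$, and Theorem \ref{thm:NHIM} applies to $\Gamma$.
\item $\Omega$ is bi-saturated, and $h_\lambda$ is constant on the strong leaves in $\Omega$.
\item Every strong stable leaf meets $W^u(\Gamma)$. Every strong unstable leaf meets $W^s(\Gamma)$ in infinitely many points.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) For each $a$, the field $R_a+w\cdot\partial_\theta$ on $Y\times T$ generates a torus extension of an Anosov flow. It has strong line bundles $E^s_0,E^u_0$. On the bundle spanned by the field and by $\partial_\theta$, its derivative is bounded uniformly in time. Add $T\widetilde A$ to this last bundle and extend the derivative by the identity on $T\widetilde A$. For $t_0$ large, the resulting linear maps satisfy \eqref{eq:PH}. They and their splitting are independent of $\theta$ and $\lambda$.

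Measure tangent vectors to $N$ by $(\xi,\delta y,\delta\theta)$, where $\xi=\lambda^{-3/2}\delta a$. In these variables the variational equations of \eqref{eq:model} are
\[
\dot\xi=O(\lambda^{1/2}),\qquad
\dot{\delta y}=D_yR_a\,\delta y+O(\lambda^{3/2}),\qquad
\dot{\delta\theta}=D_yw\,\delta y+O(\lambda^{1/2}),
\]
with error terms linear in $(\xi,\delta y,\delta\theta)$ and uniform in $P\in\cB_1$. Indeed $V$ contributes $\lambda^{2-3/2}$ to the first equation, and the twist $D\nu$ contributes $\lambda^{3/2-1}$ to the last. During the time $t_0$ the variables $(a,y)$ stay within $O(\lambda^2)$ of an orbit of $R_a$. The cone criterion gives \eqref{eq:PH} for small $\lambda$.

It also shows that $E^s\to E^s_0$ and $E^u\to E^u_0$ uniformly as $\lambda\to0$. This convergence holds in a fixed metric as well, since there the $a$-components are smaller still. On $\Gamma$ the variable $a$ is constant, $y$ is periodic and $\theta$ is obtained by a quadrature, so derivatives grow at most polynomially. Finally $\dim\Gamma=2d+2=\dim E^c$.

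(ii) The same cone argument applies inside each invariant fibre over $\partial A$, so $E^s$ and $E^u$ are tangent to these fibres. By unique integrability, no leaf through a point of $\Omega$ reaches $\partial\Omega$. A continuous first integral on $\overline\Omega$ takes the same value on asymptotic orbits.

(iii) Since $E^s_0$ and $E^u_0$ are uniquely integrable, strong segments of bounded length converge uniformly, as $\lambda\to0$, to their integral curves. These project onto the strong leaves of $R_a$. By Proposition \ref{prop:K}(iii), every integral curve of $E^s_0$ of a certain fixed length crosses transversally the hypersurface swept out by bounded integral curves of $E^u_0$ through $\Gamma$. A transverse intersection survives $C^0$-small changes of the two parametrisations, and compactness makes this uniform. Hence, for small $\lambda$, every sufficiently long stable segment meets $W^u(\Gamma)$. The same argument applies to unstable segments, and each leaf contains infinitely many disjoint ones.
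\end{proof}

\subsection{Non-degeneracy condition}

A \defn{homoclinic point} is a point $z\in\Omega\setminus\Gamma$ of $W^s(\Gamma)\cap W^u(\Gamma)$. By Proposition \ref{prop:PH}, every point of $\Gamma\cap\Omega$ equals $\pi_-(z)$ for some homoclinic $z$. Such a $z$ is not in $\Gamma'$, so $\beta(z)\ne0$.

The two manifolds are automatically transverse at $z$. Their local sheets meet in a manifold $\Sigma$ tangent to $E^c$, and $\pi_\pm:\Sigma\to\Gamma\cap\Omega$ are local diffeomorphisms preserving $h_\lambda$. Moreover $\pi_\pm^*\omega=\omega|_\Sigma$, as in \cite{DLS}. Indeed the difference of the two sides, evaluated on two vectors carried by the flow, is constant in time. It tends to zero as $t\to\pm\infty$, because the vectors approach their projections exponentially and grow only polynomially.

Thus $\Sigma$ is symplectic of dimension $2d+2$. The tori $\Gamma_a$ are Lagrangian in $\Gamma$, being spanned by the hamiltonian fields of the commuting functions $I$ and $K$. So the submersions
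\[
a_\pm=a\circ\pi_\pm:\Sigma\to A
\]
have Lagrangian fibres. These are tangent to $X_{h_\lambda}$ and lie in energy levels. Therefore $\ker\d a_\pm(z)$ define two Lagrangian subspaces $\ell_\pm(z)$ of the $2d$-dimensional symplectic space
\begin{equation}\label{eq:reduced}
(T_z\Sigma\cap\ker\d h_\lambda)/\R X_{h_\lambda}.
\end{equation}

\begin{definition}\label{def:nondeg}
The function $P$ is \defn{non-degenerate at} $(\lambda,a)$ if $h_\lambda$ has a homoclinic point $z$ with $a_-(z)=a$ and $\ell_-(z)\cap\ell_+(z)=0$.
\end{definition}

The next lemma is proved in Section \ref{s:generic}.

\begin{lemma}\label{lem:generic}
The functions that are non-degenerate at every point of $(0,\lambda_0)\times A$ form a dense $G_\delta$ subset of $\cB_1$.
\end{lemma}

\subsection{Ergodicity}

\begin{theorem}\label{thm:main}
Let $h$ be a superintegrable system of complexity two and let $\eta>0$. There are $K,\beta\in\cA$, a relatively compact open set $\Omega$ with $\vol\Omega>(1-\eta)\vol M$, a number $\lambda_0>0$ and a dense $G_\delta$ set $\mathcal G\subset\cB_1$ with the following property. For every $P\in\mathcal G$ and every $\lambda\in(0,\lambda_0)$, the Hamiltonian
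\[
h_\lambda=h+\lambda K+\lambda^3\beta P
\]
leaves $\Omega$ invariant and is ergodic on each component of $\Omega$. If $d\ge3$ then $\Omega$ is connected.
\end{theorem}

\begin{proof}
Take the objects constructed above, and let $\mathcal G$ be the set of Lemma \ref{lem:generic}. Fix $P\in\mathcal G$ and $\lambda$. We work in one component of $\Omega$, and keep the notation $\Omega$ and $A$ for it.

Let $\psi$ be continuous on $N$ and let $r\in\R$. The points of $\Omega$ where the upper forward time average of $\psi$ exceeds $r$ form a union of strong stable leaves. The corresponding set for backward averages is a union of strong unstable leaves. The flow preserves volume on $\Omega$, so by Birkhoff's theorem the two sets agree almost everywhere. Let $Z$ be the set of their density points in $\Omega$. It is a Borel set, invariant under the flow, and it is bi-saturated by Theorem \ref{thm:BW}. Time averages of continuous functions are dense among the invariant functions in $L^2(\Omega)$. It therefore suffices to show that $Z$ agrees almost everywhere with a union of energy levels.

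\emph{The trace of $Z$ on $\Gamma$.} By Proposition \ref{prop:K}(v), there is a measurable $\zeta:A\to\{0,1\}$ such that the indicator function of $Z$ equals $\zeta\circ a$ almost everywhere on $\Gamma\cap\Omega$, for the volume of $\Gamma$. Fix $a^0\in A$ and take a homoclinic point $z$ as in Definition \ref{def:nondeg}. A point of $\Sigma$ lies in $Z$ if and only if its image under $\pi_-$ does, and the same is true for $\pi_+$. Both maps are local diffeomorphisms, so
\[
\zeta\circ a_-=\zeta\circ a_+\qquad\text{almost everywhere on }\Sigma.
\]
As a distribution, this function is annihilated by the vector fields in $\ker\d a_-$ and by those in $\ker\d a_+$. By non-degeneracy these fields together span $T\Sigma\cap\ker\d h_\lambda$ near $z$. So near $z$ the function depends only on $h_\lambda=e_\lambda\circ a_-$. It follows that near $a^0$ the function $\zeta$ is almost everywhere a function of $e_\lambda$.

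This holds at \emph{every} $a^0\in A$. By a countable covering and Fubini's theorem, $\zeta$ is locally almost everywhere constant on almost every level of the submersion $e_\lambda$. These levels are connected. Hence there is a Borel set $\mathcal E\subset\R$ such that the symmetric difference
\[
Z'=Z\,\triangle\,\big(\Omega\cap h_\lambda^{-1}(\mathcal E)\big)
\]
meets $\Gamma$ in a null subset of $\Gamma$.

\emph{From $\Gamma$ to $\Omega$.} The set $Z'$ is bi-saturated, by Proposition \ref{prop:PH}(ii). Therefore $Z'\cap W^u(\Gamma)=\pi_-^{-1}(Z'\cap\Gamma)$, which is null in $W^u(\Gamma)$ because $\pi_-$ is a submersion. The hypersurface $W^u(\Gamma)$ is transverse to the strong stable foliation and meets every leaf. By absolute continuity $\vol Z'=0$.
\end{proof}

\begin{cor}[Diffusion of most trajectories]\label{cor:diffusion}
Let $d\ge2$, $P\in\mathcal G$ and $0<\lambda<\lambda_0$.
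\begin{enumerate}
\item For almost every trajectory $z(t)$ of $h_\lambda$ in $\Omega$, the closure of $\{I(z(t)):t\ge0\}$ contains a whole level of $g|_{I(\Omega)}$.
\item Let $\delta>0$. For every Hamiltonian sufficiently $C^2$-close to $h_\lambda$, the initial conditions whose momentum passes within $\delta$ of every point of some such level have volume greater than $(1-\eta)\vol M$.
\end{enumerate}
\end{cor}

\begin{proof}
By ergodicity, almost every forward trajectory is dense in its energy level within its component of $\Omega$. That level meets $\Gamma$, by Proposition \ref{prop:PH}(ii) and (iii). So it contains the tori $\Gamma_a$ for all $a$ in a level of $e_\lambda$, and Proposition \ref{prop:K}(i) gives (i). It follows that, on a compact set of volume greater than $(1-\eta)\vol M$, the property in (ii) holds for $h_\lambda$ with $\delta/2$ and within a bounded time. Continuous dependence of the flow on the Hamiltonian gives (ii).
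\end{proof}

\begin{example}[Action-angle variables]
Let $g$ be any non-constant analytic function of the first $n-2$ actions on $\mathbb T^n\times\R^n$, with $n\ge4$. An instance is $\frac12(I_1^2+\dots+I_{n-2}^2)$. Take $M=\mathbb T^n\times B\times B'$, where $B$ is a bounded domain satisfying Definition \ref{def:system}(ii) and $B'$ is a disc. Theorem \ref{thm:main} applies with $d=n-2$. By contrast, if $g$ depends non-degenerately on all $n$ actions, KAM theory confines any drift of order one to a set of measure $O(\sqrt\lambda)$.
\end{example}

\begin{example}[Two free tops]
Consider two free axisymmetric rigid bodies, with phase space $T^*SO(3)\times T^*SO(3)$ and symmetry group $G=(SO(3)\times S^1)^2$. Let $\Phi_i\in\R^3$ be the angular momentum of the $i$-th body, $L_i=|\Phi_i|$, and $J_i$ the component of $\Phi_i$ along the axis of the body. With moments of inertia $A_i,A_i,C_i$,
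\[
h=\sum_{i=1}^2\Big(\frac{L_i^2-J_i^2}{2A_i}+\frac{J_i^2}{2C_i}\Big),
\]
and every motion is a relative equilibrium for $G$.

Let $M=\{h<1,\ |J_i|<L_i\}$, which has full measure in $\{h<1\}$. The function $L_i$ generates the rotation about $\Phi_i$, and $J_i$ generates the rotation about the axis of the body. The two axes are distinct, so $I=(L_1,J_1,L_2,J_2)$ generates a free action with $d=4$. The reduced spaces are the coadjoint orbits $S^2\times S^2$. The function $g$ is a positive definite quadratic form on a truncated convex cone, so Definition \ref{def:system} is satisfied. The components of the momentum map $(\Phi_1,J_1,\Phi_2,J_2)$ of $G$ embed $M/T$ in $\R^8$, and we can take for $\cA$ the polynomials in them.

Thus there is an analytic coupling, with $K$ and $\beta$ polynomial in the momentum, under which the pair of tops is ergodic outside a fraction $\eta$ of the phase space, however weak the coupling. Along almost every trajectory in $\Omega$, time averages equal the microcanonical averages over $\Omega$. For small $\eta$, along most trajectories nearly all the kinetic energy passes back and forth between the two bodies.
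\end{example}

\begin{example}[Kepler problems]
Take $k\ge2$ uncoupled spatial Kepler problems, with Delaunay actions $|H_i|<G_i<L_i$ and $L$ in an open box with compact closure in $(0,\infty)^k$. Then $h=-\sum\mu_i/(2L_i^2)$. Let $T$ be generated by all the actions except $H_1$ and $H_2$. The function $h$ is linear in the variables $L_i^{-2}$, from which Definition \ref{def:system} follows, with $d=3k-2$. So there are analytic perturbations under which, for all small $\lambda$, the semi-major axes of most trajectories change by amounts of order one. Perpetual stability of most planetary motions cannot be deduced from the smallness and analyticity of the interaction alone.
\end{example}

\begin{remark}
The theorem does not reach $\eta=0$, gives no bound on the time of drift, and says nothing about a prescribed perturbation such as mutual gravitation. Genericity refers to $P$, with the factor $\beta$ fixed. Corollary \ref{cor:diffusion}(ii) is what we can assert for arbitrary nearby Hamiltonians.
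\end{remark}

\section{Proof of Lemma \ref{lem:generic}}\label{s:generic}

By Theorem \ref{thm:NHIM}, non-degeneracy is an open condition on $(\lambda,a,P)$. Hence, for a compact set $\mathcal C\subset(0,\lambda_0)\times A$, the set $\mathcal G(\mathcal C)$ of those $P\in\cB_1$ that are non-degenerate throughout $\mathcal C$ is open. By Baire's theorem it suffices to show that it is dense. This follows, by taking a finite covering of $\mathcal C$, from the following local statement:
\begin{quote}
For every $(\lambda^0,a^0,P^0)$ there is a compact neighbourhood $\mathcal V$ of $(\lambda^0,a^0)$ such that $\mathcal G(\mathcal V)$ is dense in a neighbourhood of $P^0$.
\end{quote}
We first find suitable perturbations with small support and then approximate them in $\cB$, a device which goes back to \cite{BT}.

\emph{Many homoclinic points.} Put $m=d+3$. Choose points $p_1,\dots,p_m$ of the torus $\Gamma_{a^0}$ on distinct orbits, and extend them to smooth local sections $p_i(a)\in\Gamma_a$. Choose homoclinic points $z_i$ with $\pi_-(z_i)=p_i$. Their orbits are distinct and accumulate only on $\Gamma$. The leaf through $p_i$ meets $W^s(\Gamma)$ transversally at $z_i$, so $z_i$ continues to nearby $(\lambda,a,P)$, with $\pi_-(z_i)=p_i(a)$.

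Consider a linear family $P^0+\sum s_lP_l$ with finitely many parameters $s$. Trivialise the spaces \eqref{eq:reduced} at the points $z_i$, symplectically and smoothly in the parameters, so that $\ell_-(z_i)$ becomes a fixed Lagrangian subspace $\ell_0\subset\R^{2d}$. Writing $\Lambda$ for the Lagrangian Grassmannian of $\R^{2d}$, we obtain a smooth map
\[
\Theta(\lambda,a,s)=\big(\ell_+(z_1),\dots,\ell_+(z_m)\big)\in\Lambda^m .
\]

\emph{Making $\Theta$ a submersion.} Work at $(\lambda^0,a^0,P^0)$. On the homoclinic manifold $\Sigma_i$ take Darboux coordinates $(\sigma,e,x)$ centred at $z_i$, with $x\in\R^{2d}$, in which $h_\lambda=e+\mathrm{const}$ and $X_{h_\lambda}=\partial_\sigma$. Let $\kappa(\sigma)$ have integral one and support in a short interval of small positive values of $\sigma$. For a quadratic form $Q$ on $\R^{2d}$ consider the function $\kappa(\sigma)Q(x)$, multiplied by a cut-off equal to one near $(e,x)=0$.

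Extend it, linearly in $Q$, to a function $\varphi_{i,Q}$ on $M$ whose differential along $\Sigma_i$ vanishes on the symplectic orthogonal of $T\Sigma_i$. We take the support in a small flow box around $z_i$. This box lies in $\Omega\cap\{\beta\ne0\}$, meets the orbit of $z_i$ in a single segment, and misses the closures of the other $m-1$ orbits. Adding $\varphi_{i,Q}$ to the Hamiltonian amounts to adding the smooth function $\varphi_{i,Q}/((\lambda^0)^3\beta)$ to $P^0$.

The new vector field is still tangent to $\Sigma_i$. Near the orbit of $z_i$ it has $\dot\sigma=1$ and $\dot x=\kappa(\sigma)X_Q(x)$. For small $Q$, an orbit of $\Sigma_i$ starting near $z_i$ therefore leaves the box with $x$ replaced by $\exp(X_Q)x$ and with the same energy. It meets the support at no other time. So $z_i$, the germ of $\Sigma_i$ at $z_i$ and the map $\pi_-$ are unchanged, while $\pi_+$ is composed with $\exp(X_Q)$. That is,
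\[
\ell_-(z_i)\ \text{is unchanged},\qquad \ell_+(z_i)\ \text{becomes}\ \exp(-X_Q)\,\ell_+(z_i).
\]
Nothing changes at the other points $z_j$.

The symplectic group acts transitively on $\Lambda$. Let $i$ run from $1$ to $m$ and let $Q$ run through a basis of quadratic forms. We obtain smooth functions $P_l$ for which $\Theta$ is a submersion at $(\lambda^0,a^0,0)$, using trivialisations that are independent of $s$ at $(\lambda^0,a^0)$.

\emph{Passing to $\cB$.} By Theorem \ref{thm:NHIM} and the comment after it, $\Theta$ varies continuously in the $C^1$ topology with the functions $P^0$ and $P_l$. Since $\cB$ is dense in $C^\infty(M)$, we may replace the $P_l$ by elements of $\cB$ and retain the submersion property. For the same reason there is a compact neighbourhood $\mathcal V$ of $(\lambda^0,a^0)$ such that, for every $P$ near $P^0$ in $\cB_1$, the map $\Theta$ of the family $P+\sum s_lP_l$ is a submersion near $\mathcal V\times\{0\}$.

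\emph{Counting dimensions.} The set $\Lambda_0\subset\Lambda$ of subspaces not transverse to $\ell_0$ is a finite union of submanifolds of positive codimension. So, near $\mathcal V\times\{0\}$, the set $\Theta^{-1}(\Lambda_0^m)$ is a finite union of submanifolds of codimension at least $m=d+3$. The variables $(\lambda,a)$ account for only $d+2$ dimensions, and hence the projection of this set to the space of parameters $s$ has measure zero.

For small $s$ outside this projection, and for every $(\lambda,a)\in\mathcal V$, at least one of the $m$ homoclinic points has $\ell_-\cap\ell_+=0$. Thus $P+\sum s_lP_l\in\mathcal G(\mathcal V)$ for arbitrarily small $s$. This proves the local statement and the lemma. \qed

\begin{thebibliography}{99}\small
\bibitem{Arnold63} V.~I. Arnold, Small denominators and problems of stability of motion in classical and celestial mechanics, \emph{Russian Math. Surveys} 18 (1963), no.~6.
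\bibitem{Arnold64} V.~I. Arnold, Instability of dynamical systems with several degrees of freedom, \emph{Soviet Math. Dokl.} 5 (1964).
\bibitem{BP} M.~Brin and Ya.~Pesin, Partially hyperbolic dynamical systems, \emph{Math. USSR Izv.} 8 (1974).
\bibitem{BT} H.~W. Broer and F.~M. Tangerman, From a differentiable to a real analytic perturbation theory, applications to the Kupka Smale theorems, \emph{Ergodic Theory Dynam. Systems} 6 (1986).
\bibitem{BCI} D.~Burago, D.~Chen and S.~Ivanov, Flexibility of sections of nearly integrable Hamiltonian systems, preprint (2020).
\bibitem{BW} K.~Burns and A.~Wilkinson, On the ergodicity of partially hyperbolic systems, \emph{Ann. of Math.} 171 (2010).
\bibitem{CP} L.~Chierchia and G.~Pinzari, The planetary $N$-body problem: symplectic foliation, reductions and invariant tori, \emph{Invent. Math.} 186 (2011).
\bibitem{DLS} A.~Delshams, R.~de la Llave and T.~M. Seara, Geometric properties of the scattering map of a normally hyperbolic invariant manifold, \emph{Adv. Math.} 217 (2008).
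\bibitem{Dirac} P.~A.~M. Dirac, Generalized Hamiltonian dynamics, \emph{Canad. J. Math.} 2 (1950).
\bibitem{Fasso} F.~Fass\`o, Superintegrable Hamiltonian systems: geometry and perturbations, \emph{Acta Appl. Math.} 87 (2005).
\bibitem{Fenichel} N.~Fenichel, Asymptotic stability with rate conditions II, \emph{Indiana Univ. Math. J.} 26 (1977).
\bibitem{FM} M.~Fontaine and J.~Montaldi, Persistence of stationary motion under explicit symmetry breaking perturbation, arXiv:1712.05943.
\bibitem{GT} V.~Gelfreich and D.~Turaev, Arnold diffusion in a priori chaotic symplectic maps, \emph{Comm. Math. Phys.} 353 (2017).
\bibitem{Givental} A.~B. Givental, Lagrangian imbeddings of surfaces and unfolded Whitney umbrella, \emph{Funct. Anal. Appl.} 20 (1986).
\bibitem{GMO} F.~Grabsi, J.~Montaldi and J.-P. Ortega, Bifurcation and forced symmetry breaking in Hamiltonian systems, arXiv:math/0312356.
\bibitem{Hedlund} G.~A. Hedlund, Fuchsian groups and transitive horocycles, \emph{Duke Math. J.} 2 (1936).
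\bibitem{HPS} M.~Hirsch, C.~Pugh and M.~Shub, \emph{Invariant Manifolds}, Lecture Notes in Math. 583, Springer, 1977.
\bibitem{Katok} A.~Katok, Ergodic perturbations of degenerate integrable Hamiltonian systems, \emph{Math. USSR Izv.} 7 (1973).
\bibitem{LMS} L.~Lazzarini, J.-P. Marco and D.~Sauzin, Measure and capacity of wandering domains in Gevrey near-integrable exact symplectic systems, \emph{Mem. Amer. Math. Soc.} 257 (2019).
\bibitem{NP} M.~Nassiri and E.~Pujals, Robust transitivity in Hamiltonian dynamics, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 45 (2012).
\bibitem{Nekhoroshev} N.~N. Nekhoroshev, An exponential estimate of the time of stability of nearly-integrable Hamiltonian systems, \emph{Russian Math. Surveys} 32 (1977), no.~6.
\bibitem{Poschel} J.~P\"oschel, Integrability of Hamiltonian systems on Cantor sets, \emph{Comm. Pure Appl. Math.} 35 (1982).
\end{thebibliography}

\end{document}
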